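\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newenvironment{proofof}[1]{\begin{trivlist}
\item[\hspace{\labelsep}{\bf Proof of #1:}]}{\qed\end{trivlist}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\pairs}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tv}{tv}
\DeclareMathOperator{\Ent}{H}
\DeclareMathOperator{\polylog}{polylog}

\title{Two Passes Are Necessary and Sufficient for Sparse Spanners\\ in Dynamic Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many passes over a stream of edge insertions and deletions are needed to build a sparse spanner. With $\tO(n^{1+1/k})$ space, the best known stretch for two passes was exponential in $k$, and for any constant number of passes it was superpolynomial in $k$.

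For two passes, we obtain stretch $3k-3$, which is optimal up to a constant factor. The algorithm rests on a sampling theorem: if every node keeps a few random edges, and a few edges to globally sampled neighbors, then almost every other edge closes a short cycle with the kept ones. For $p\ge 2$ passes, the same theorem gives stretch $2k+2\lceil k/p\rceil-1$.

For one pass, we prove the first polynomial lower bound on the stretch that holds for arbitrary algorithms. In the original dynamic stream model, which allows parallel edges, stretch $t$ requires $\Omega(n^2/(t^3\log n))$ bits on streams of polynomial length. On streams of length $n^{O(\log t)}$ it requires $\Omega(n^2/(t\log n))$ bits, which is tight up to polylogarithmic factors.
\end{abstract}

\section{Introduction}

Spanners are the standard way to store the distances of a large graph in little space. A \emph{$t$-spanner} is a subgraph in which no distance grows by more than a factor of $t$, called the \emph{stretch}. Every $n$-node graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. At this size, stretch $\Omega(k)$ is unavoidable, and $2k-1$ is optimal under the Erd\H{o}s girth conjecture. Building a spanner amounts to finding short cycles, since an edge may be left out exactly when it closes a short cycle with the edges that are kept.

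In the \emph{dynamic stream} model of Ahn, Guha and McGregor~\cite{AGM12}, the graph is given as a sequence of edge insertions and deletions, and the algorithm makes a few passes over this sequence. Connectivity and cuts can be handled in a single pass, but distances have proved harder. With $\tO(n^{1+1/k})$ space, Kapralov and Woodruff~\cite{KW14} obtained stretch $2^k$ in two passes. Filtser, Kapralov and Nouri~\cite{FKN21} improved this to $2^{k/2+O(1)}$, and left open the optimal tradeoff between passes, stretch and space. Our main algorithmic result determines the stretch up to a constant factor whenever there are at least two passes.

\begin{theorem}\label{thm:two}
Given an integer $2\le k\le\log n$, there is a randomized two-pass dynamic stream algorithm which uses $\tO(n^{1+1/k})$ space and w.h.p.\ outputs a $(3k-3)$-spanner with $\tO(n^{1+1/k})$ edges. For odd $k$, the stretch is $3k-4$.
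\end{theorem}

In particular, two passes and $\tO(n)$ space give stretch $O(\log n/\log\log n)$, where the previous bound was $n^{O(1/\log\log n)}$.

Our use of sampled neighbors resembles the approach to cycle detection of Censor-Hillel, Fischer, Gonen, Le Gall, Leitersdorf and Oshman~\cite{CFGLLO20}. They look for a cycle through a high-degree node by starting from a random \emph{neighbor} of it, because such a neighbor can be hit by sampling nodes blindly. Blind sampling is also available in the first pass over a dynamic stream, before we know which edges will survive. Nodes sampled at rate about $1/D$ gather all nodes of degree $D$ into about $n/D$ stars, and a star can pool the random edges drawn by its members. We show that the stars and the random edges together close a short cycle through all but $\tO(n^{1+1/k})$ edges (Theorem~\ref{thm:sample}). The second pass collects the exceptions.

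A second application of the sampling theorem shows that a constant number of passes brings the stretch arbitrarily close to $2k$.

\begin{theorem}\label{thm:many}
Given integers $2\le p\le k\le\log n$, there is a randomized $p$-pass dynamic stream algorithm which uses $\tO(n^{1+1/k})$ space and w.h.p.\ outputs a $(2k+2\lceil k/p\rceil-1)$-spanner with $\tO(n^{1+1/k})$ edges.
\end{theorem}

Our last result shows that the second pass cannot be removed.

\begin{theorem}\label{thm:lower}
Let $t\ge2$ be an integer. Suppose that a one-pass dynamic stream algorithm uses $M\ge n$ bits, and outputs a $t$-spanner with probability at least $2/3$.
\begin{enumerate}
\item[(a)] If it does so on all streams of length $n^{O(\log t)}$, then $M=\Omega(n^2/(t\log n))$.
\item[(b)] If it does so on all streams of length $n^{O(1)}$, then $M=\Omega(n^2/(t^3\log n))$.
\end{enumerate}
\end{theorem}

Thus stretch $n^{o(1)}$ in one pass requires $n^{2-o(1)}$ bits. Part (a) matches the $\tO(n^2/t)$-space one-pass algorithm of~\cite{KW14}. We stress that Theorem~\ref{thm:lower} uses parallel edges, which the model of~\cite{AGM12,KW14} allows and our algorithms handle. For simple graphs, one pass and $\tO(n)$ space give stretch $\tO(n^{2/3})$~\cite{FKN21}, and we do not resolve whether that bound is optimal.

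\subparagraph*{Related work.}
The following bounds are for space $\tO(n^{1+1/k})$. The algorithm of Baswana and Sen~\cite{BS07} gives stretch $2k-1$ in $k$ passes~\cite{AGM12}, and this was reduced to $\lfloor k/2\rfloor+1$ passes in~\cite{FWY20}. With $O(\log k)$ passes, stretch $k^{\log 5}$ was shown in~\cite{AGM12} and improved to $O(k^{\log 3})$ in~\cite{BDGMN21,FKN21}. The tradeoffs of~\cite{FKN21} interpolate between these results and the two-pass bound.

Constant-round spanner algorithms are known in the Congested Clique and in massively parallel computation~\cite{DFKL21,CZ22,FHO22}, and these are the closest to our technique. Dory et al.~\cite{DFKL21} contract stars separately for each degree class. Fischer, Horowitz and Oshman~\cite{FHO22} run the Baswana--Sen algorithm on a random sample of each contracted graph, and obtain stretch $6k-1$. We use both ideas. Their algorithm could be adapted to a constant number of passes, although we know of no such statement in the literature. Our sample is drawn before the stars or the degrees are known. We bound the number of individual edges that it fails to cover, which is what Theorem~\ref{thm:many} needs, and we grow clusters at a rate that halves the stretch. Analogous sampling lemmas are known for spanning forests~\cite{KKT95,HKTZZ19}.

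To our knowledge, one-pass lower bounds beyond the girth bound were known only for restricted sketches, namely incidence sketches~\cite{CKL22} and random Gaussian sketches~\cite{AKY23}. Our hard graph is a chain of dense blocks, of the kind proposed in~\cite{FKN21}. Forcing an algorithm to act like a linear sketch by feeding it many irrelevant updates is an idea from~\cite{LNW14,HLY19}; see also~\cite{JLY26}. Lemma~\ref{lem:rank} is in the spirit of the entropic proof of Chang's lemma~\cite{IMR14}. The proof of Lemma~\ref{lem:chain}(a) is inspired by edge strengths~\cite{BK15} and by gluing arguments for graph matroids~\cite{Gar24}.

\section{Preliminaries}

\subparagraph*{Definitions.}
Let $V$ be a set of $n$ nodes, and let $\pairs=\binom V2$. A dynamic stream is a sequence of updates, each of which adds $+1$ or $-1$ to the multiplicity of one pair. Multiplicities start at zero and are never negative. The input is the unweighted graph $G=(V,E)$ of the pairs whose final multiplicity is positive, and degrees count distinct neighbors. All our streams have length $n^{O(\log n)}$. Logarithms are binary, $\tO$ hides $\polylog n$ factors, and $n$ is sufficiently large. We write $\lambda=\lceil c\log n\rceil$ for a large constant $c$, and w.h.p.\ means with probability $1-n^{-\Omega(c)}$.

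A subgraph $H$ \emph{$t$-covers} a pair $\{u,v\}$ if $d_H(u,v)\le t$. A subgraph that $t$-covers every edge of $G$ is a $t$-spanner.

\begin{lemma}[Moore bound, see~\cite{AHL02}]\label{lem:moore}
An $n$-node graph with no cycle of length at most $2k$ has at most $n^{1+1/k}+n$ edges.
\end{lemma}

\subparagraph*{Sampling in Dynamic Streams.}
Our algorithms access the stream only through $\ell_0$-samplers. These are usually stated for polynomial multiplicities, and longer streams only require longer counters.

\begin{lemma}[$\ell_0$-sampling~\cite{JST11}]\label{lem:sampler}
Let $A\subseteq\pairs$ be fixed before a pass, with membership decidable from the stored data. Using $\polylog n$ additional bits, the pass can return a uniformly random edge of $E\cap A$, or report that there is none, up to an error of $n^{-c}$ in total variation distance.
\end{lemma}

We use $\tO(n^2)$ independent samplers at most, so we treat them as exact. If $|E\cap A|\le x$ for a known $x$, then $\lceil x\lambda\rceil$ samplers w.h.p.\ return all of $E\cap A$. We call this \emph{collecting} $E\cap A$.

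\section{Two-Pass Algorithm for $(3k-3)$-Spanners}

The algorithm of Theorem~\ref{thm:two} spends its first pass on drawing the following subgraph.

\begin{definition}[$(s,h)$-sample]
Let $s\ge1$, and let $0\le h\le\log n$ be an integer. An \emph{$(s,h)$-sample} of $G$ has two kinds of edges.
\begin{enumerate}
\item For every power of two $D\le n$, the set $X_D$ contains each node independently with probability $\min\{1,\lambda/D\}$. Every node $v$ that has a neighbor in $X_D$ keeps the edge to a random such neighbor, denoted $\sigma_D(v)$.
\item There are $h+1$ further independent \emph{batches}, numbered $0,\dots,h$. In each batch, every non-isolated node draws $\lceil s\lambda\rceil$ of its edges, uniformly and independently.
\end{enumerate}
\end{definition}

The sets $X_D$ are chosen and stored in advance, so by Lemma~\ref{lem:sampler} an $(s,h)$-sample can be drawn in one pass with $\tO(ns)$ space. Our key statement is that it covers almost all the edges, however dense $G$ is.

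\begin{theorem}\label{thm:sample}
Let $H$ be an $(s,h)$-sample of $G$, and let $\Gamma\ge1$. The following hold w.h.p.
\begin{enumerate}
\item[(a)] If $\Gamma^{h+1}\ge n/s$, then $H$ $(6h+5)$-covers all but $O((n\Gamma/s)\log^3n)$ edges of $G$.
\item[(b)] If $\Gamma^{h+1}\ge n$, then $H$ $(6h+3)$-covers all but $O((n\Gamma/s)\log^3n)$ edges of $G$.
\end{enumerate}
\end{theorem}

We first derive Theorem~\ref{thm:two}, and then prove Theorem~\ref{thm:sample} in Sections~\ref{sec:stars} and~\ref{sec:clusters}.

\subsection{Proving Theorem~\ref{thm:two}}

\begin{proofof}{Theorem~\ref{thm:two}}
Let $s=n^{1/k}$ and $\Gamma=s^2$. For odd $k$, take $h=(k-3)/2$ and $t=6h+5=3k-4$, so that $\Gamma^{h+1}=n/s$. For even $k$, take $h=(k-2)/2$ and $t=6h+3=3k-3$, so that $\Gamma^{h+1}=n$.

The first pass draws an $(s,h)$-sample $H$. By Theorem~\ref{thm:sample}, w.h.p.\ only $O(n^{1+1/k}\log^3n)$ edges are not $t$-covered by $H$. A BFS in $H$ decides whether a given pair is $t$-covered, so the second pass can collect these edges. Together with $H$ they $t$-cover all of $E$.
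\end{proofof}

\subsection{Phase I: Stars Around Sampled Neighbors}\label{sec:stars}

The objects defined from here on are used only in the analysis. An edge has \emph{class $D$} if the smaller of the degrees of its endpoints is in $[D,2D)$. There are $O(\log n)$ classes, so we fix $D$, and show that $O(\lambda^2n\Gamma/s)$ edges of class $D$ are left uncovered. Let $\tau=2D/s$.

\begin{lemma}\label{lem:hit}
A fixed set of at least $\tau$ edges of class $D$ is missed by a given batch with probability at most $e^{-\lambda}$.
\end{lemma}
\begin{proof}
Assign each edge of the set to an endpoint of degree less than $2D$, and let $a_v$ be the number of edges assigned to $v$. The probability is at most $\prod_v(1-a_v/(2D))^{s\lambda}\le e^{-s\lambda\tau/(2D)}$.
\end{proof}

If $D\le s/2$ then $\tau\le1$, and w.h.p.\ $H$ contains every edge of class $D$. We therefore assume that $D>s/2$.

W.h.p., $|X_D|\le2\lambda n/D$, and every node of degree at least $D$ has a neighbor in $X_D$. Partition these nodes according to $\sigma_D$. We call each part a \emph{star}, and call the common value of $\sigma_D$ its \emph{center}. There are at most $2\lambda n/D$ stars, any two members of a star are within distance $2$ in $H$, and both endpoints of every edge of class $D$ belong to stars.

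\subsection{Phase II: Growing Clusters of Stars}\label{sec:clusters}

We define clusters for levels $0,\dots,\ell$, where $\ell\le h$ is chosen below. The clusters of one level are disjoint unions of stars, and a star is \emph{alive} at that level if it belongs to one of them. At level $0$ each star is a cluster, whose \emph{root} is its center.

To pass from level $i$ to level $i+1$, let each cluster \emph{survive} independently with probability $1/\Gamma$. A surviving cluster keeps its root and its stars. Any other alive star joins a surviving level-$i$ cluster to which it has an edge in batch $i$. If there is no such cluster, the star \emph{dies at level $i$}.

A member of a joining star reaches the old cluster using two star edges and one batch edge. By induction, all members of a level-$i$ cluster are within distance $3i+1$ of its root in $H$. Note also that batch $i$ is independent of the level-$i$ clusters and of their survival.

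For an alive star $S$ and a cluster $C$ of level $i$, let $E(S,C)$ be the set of class-$D$ edges with one endpoint in $S$ and the other in $C$. These edges are \emph{thick for $S$} at level $i$ if $|E(S,C)|\ge\tau$, and \emph{thin for $S$} otherwise.

\begin{lemma}\label{lem:thin}
W.h.p., for every level $i$ and every star $S$ that is alive at level $i$:
\begin{enumerate}
\item $H$ $(6i+5)$-covers every edge that is thick for $S$ at level $i$.
\item If $S$ dies at level $i$, then fewer than $8\lambda\Gamma\tau$ edges are thin for $S$ at level $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|E(S,C)|\ge\tau$, then by Lemma~\ref{lem:hit} batch $i$ w.h.p.\ contains an edge $\{u',v'\}$ with $u'\in S$ and $v'\in C$. For any $u\in S$ and $v\in C$, this gives $d_H(u,v)\le2+1+2(3i+1)$.

Now suppose that at least $8\lambda\Gamma\tau$ edges are thin for $S$. Sum $|E(S,C)|/\tau$ over the surviving clusters $C$ with $|E(S,C)|<\tau$. This is a sum of independent variables in $[0,1]$ with mean at least $8\lambda$, so by a Chernoff bound it is w.h.p.\ at least $1$. In that case $S$ has at least $\tau$ edges of class $D$ to surviving clusters. By Lemma~\ref{lem:hit}, batch $i$ w.h.p.\ contains one of them, and $S$ does not die.
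\end{proof}

\begin{proofof}{Theorem~\ref{thm:sample}}
For an edge of class $D$, let $i$ be the last level at which the stars of both endpoints are alive. If $i<\ell$, then one of these stars dies at level $i$, and the edge is either $(6\ell-1)$-covered or thin for that star. By Lemma~\ref{lem:thin}, the number of such thin edges is at most
\[
\frac{2\lambda n}{D}\cdot8\lambda\Gamma\tau=\frac{32\lambda^2n\Gamma}{s}.
\]

It remains to handle the edges with $i=\ell$. Each level-$0$ cluster reaches level $\ell$ independently with probability $\Gamma^{-\ell}$. Hence, w.h.p., the number of level-$\ell$ clusters is
\[
N=O\left(\lambda\left(1+\frac{n}{D\Gamma^{\ell}}\right)\right).
\]

For part (a), take $\ell=h$. Since $D>s/2$, we have $N=O(\lambda\Gamma)$. Each star then has at most $N\tau=O(\lambda\Gamma\tau)$ thin edges at level $\ell$, for a total of $O(\lambda^2n\Gamma/s)$. The thick edges are $(6h+5)$-covered.

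For part (b), suppose first that $D>\Gamma$. Then $h\ge1$, since $D\le n\le\Gamma^{h+1}$. Taking $\ell=h-1$ again gives $N=O(\lambda\Gamma)$, and the same argument yields stretch $6h-1$. If $D\le\Gamma$, take $\ell=h$, so that $N=O(\lambda\Gamma/D)$. At this last level we use single nodes in place of stars. If a node $v$ has at least $\tau$ edges of class $D$ to a cluster $C$, then w.h.p.\ batch $h$ contains one of them, and all of them are covered with stretch $1+2(3h+1)=6h+3$. The number of remaining edges is at most $nN\tau=O(\lambda n\Gamma/s)$.
\end{proofof}

\section{Approaching Stretch $2k$ with More Passes}

A larger $\Gamma$ gives a smaller stretch, but leaves more edges than one pass can collect. We use the extra passes to reduce their number.

\begin{lemma}\label{lem:filter}
Let $R$ be the set of edges that a subgraph $H$ does not $(2k'-1)$-cover, and let $g\ge1$. Add to $H$ a total of $\lceil8gn^{1+1/k'}\rceil$ edges, drawn uniformly and independently from $R$. Then w.h.p.\ at most $|R|/g$ edges remain uncovered.
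\end{lemma}
\begin{proof}
Add the edges one at a time, and call a draw \emph{new} if it is uncovered when it is added. The new edges contain no cycle of length at most $2k'$, since the last edge of such a cycle would have been covered by the others. By Lemma~\ref{lem:moore}, there are at most $m_0=2n^{1+1/k'}$ new draws.

While more than $|R|/g$ edges are uncovered, each draw is new with conditional probability at least $1/g$. The probability that this lasts until the end is therefore at most the probability that a binomial variable with mean at least $4m_0$ is at most $m_0$. This is $e^{-\Omega(n)}$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:many}}
Let $k'=k+\lceil k/p\rceil$, $s=n^{1/k}$ and $g=s^{1/(p+1)}$, so that $n^{1/k'}\le s/g$. The first pass draws an $(s,h)$-sample with $h=\lfloor(k'+1)/3\rfloor-1$. We apply Theorem~\ref{thm:sample} with $\Gamma=n^{3/k'}\le s^3/g^3$.

If $k'\equiv1\pmod3$, then $\Gamma^{h+1}=n^{1-1/k'}\ge n/s$ and $6h+5=2k'-3$, so part (a) applies. Otherwise $\Gamma^{h+1}\ge n$ and $6h+3\le2k'-1$, so part (b) applies. In both cases, the number of edges that are not $(2k'-1)$-covered is
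\[
\tO(ns^2/g^3)=\tO(ns\cdot g^{p-2}).
\]
Each of the next $p-2$ passes applies Lemma~\ref{lem:filter}, which stores $O(ns)$ edges and divides this number by $g$. The last pass collects the remaining $\tO(ns)$ edges.
\end{proofof}

\section{Lower Bound for a Single Pass}

In this section we prove Theorem~\ref{thm:lower}. The proof has three parts.
\begin{enumerate}
\item We hide the input behind many random insertions. After this, the algorithm can detect a pair only through linear forms modulo $1$ whose values it has approximately remembered.
\item A memory of $M$ bits can hold only $O(M)$ independent forms.
\item For so small a family of forms, any form that nearly vanishes on a random chain of cliques also nearly vanishes on a pair joining the two ends of the chain. The algorithm cannot tell whether this pair is an edge, but a spanner must reveal it.
\end{enumerate}

\subparagraph*{The Hard Graph.}
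Order $V$ uniformly at random, and call the first $\lfloor n/2\rfloor$ nodes the \emph{reservoir}. The subsequent nodes form consecutive blocks $U_0,\dots,U_{t+1}$ of $b=\lfloor n/(2t+4)\rfloor$ nodes each. Let $F$ consist of all pairs inside the reservoir, and all pairs inside $U_i\cup U_{i+1}$ for $0\le i\le t$. Let $e$ be the pair consisting of the first node of $U_0$ and the first node of $U_{t+1}$. Its endpoints are at distance $t+1$ in $F$.

\subparagraph*{Forms and Rank.}
A \emph{form} is a vector $\theta\in(\mathbb R/\mathbb Z)^{\pairs}$, and $\|a\|$ denotes the distance from $a$ to the nearest integer. Fix a distribution on $\{0,1\}^{\pairs}$, and let $X,X'$ be independent samples from it. For $T\subseteq\pairs$, define
\[
|\theta|_T=\max\Big\{\Ex_{X,X'}\|\theta\cdot(X-X')\|,\ \max_{f\in T}\|\theta_f\|\Big\}.
\]
This quantity is monotone in $T$, and satisfies $|\theta\pm\theta'|_T\le|\theta|_T+|\theta'|_T$. Let $L=80n^2$.

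\begin{definition}[Control and rank]
A set $T$ \emph{controls} a pair $f$ if $\|\theta_f\|\le L|\theta|_T$ for every form $\theta$. A sequence of pairs is \emph{independent over $B$} if none of them is controlled by $B$ together with its predecessors. The length of a longest such sequence in $T$ is denoted $\rank(T\mid B)$, and we let $r=\rank(\pairs\mid\emptyset)$.
\end{definition}

A set controls its own members, and enlarging a set preserves control. We prove the next two lemmas in Sections~\ref{sec:rank} and~\ref{sec:chain}. Here $\Ent$ denotes Shannon entropy.

\begin{lemma}\label{lem:rank}
$r\le2(|\pairs|-\Ent(X))$.
\end{lemma}

\begin{lemma}\label{lem:chain}
There is a constant $c'>0$ for which the following holds. Let $\theta$ be a random form whose distribution, given the ordering of $V$, depends only on $F$. Then
\[
\Ex\|\theta_e\|\le10^{-4}+\Lambda\cdot\Ex|\theta|_F
\]
in each of the following cases:
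\begin{enumerate}
\item[(a)] $r+n\le c'n^2/(t\log n)$ and $\Lambda=L^{\lceil\log(t+1)\rceil}$.
\item[(b)] $r+n\le c'n^2/(t^3\log n)$ and $\Lambda=Ln$.
\end{enumerate}
\end{lemma}

\subsection{Proving Theorem~\ref{thm:lower}}

\begin{proofof}{Theorem~\ref{thm:lower}}
Assume for contradiction that $201M$ is at most the bound on $r+n$ in the corresponding case of Lemma~\ref{lem:chain}. Let $P=(n\Lambda)^{10}$.

\subparagraph*{Step 1: The Stream.}
Let $X_1,\dots,X_P$ be uniform in $\{0,1\}^{\pairs}$. Let $Y$ be zero outside $F$, with independent uniform entries from $\{0,\dots,P-1\}$ on $F$. Let $\beta$ be a uniform bit. All these choices are made independently.

The stream starts with $P$ phases, where phase $i$ inserts the pairs of $X_i$. Let $Z=\sum_iX_i$. A final phase adds the vector $Y+\beta\one_e-Z$, one coordinate at a time in a fixed order. No multiplicity becomes negative, and the length of the stream is $O(n^2P)$, as allowed by the theorem.

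The final multiplicities are $Y+\beta\one_e$, so a $t$-spanner contains $e$ if and only if $\beta=1$. By averaging, we may fix the random bits that the algorithm uses in each phase. Let $\Pi$ be the list of its memory states at the ends of the first $P$ phases. Then $\beta$ can be guessed with probability $2/3$ from $\Pi$, the ordering, and $Y+\beta\one_e-Z$.

\subparagraph*{Step 2: Choosing a Phase.}
The event $\Pi=\varpi$ restricts each $X_i$ separately, so $X_1,\dots,X_P$ remain independent given it. Consequently,
\[
\sum_i\big(|\pairs|-\Ent(X_i\mid\Pi)\big)=\Ent(\Pi)\le PM,
\]
and for every $\varpi$,
\[
\sum_iI(X_i;Z\mid\Pi=\varpi)\le\Ent(Z\mid\Pi=\varpi)\le n^2\log(P+1).
\]
By Markov's inequality, with probability at least $0.98$ over $\varpi$ and a uniform index $i$,
\[
|\pairs|-\Ent(X_i\mid\Pi=\varpi)\le100M
\quad\text{and}\quad
I(X_i;Z\mid\Pi=\varpi)\le J:=\frac{100n^2\log(P+1)}{P}.
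\]
Fix such $\varpi$ and $i$, and condition on $\Pi=\varpi$ from now on. This does not affect the ordering, $Y$ or $\beta$. Define $|\theta|_T$ and $r$ using the distribution of $X_i$. By Lemma~\ref{lem:rank}, $r+n\le201M$, so Lemma~\ref{lem:chain} applies.

\subparagraph*{Step 3: Shifts That Cannot Be Detected.}
Fix the ordering, and let $\mu$ be the distribution of $Y-Z$. It depends on the ordering only through $F$. For $w\in\mathbb Z^{\pairs}$, let $\tv(w)$ be the total variation distance between $\mu$ and its translate by $w$. The uniform entries of $Y$ give $\tv(\one_f)\le1/P$ for every $f\in F$.

Let $Z'=Z-X_i$. By Pinsker's inequality, the distance between the distributions of $Z'+x$ and $Z$ is at most $\sqrt J$ on average over $x\sim X_i$. So the distance between those of $Z'+x$ and $Z'+x'$ is at most $2\sqrt J$ on average. Since $Y-Z$ is the sum of $-Z'$ and a vector independent of it, we get $\Ex\tv(X-X')\le2\sqrt J$.

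\subparagraph*{Step 4: From Shifts to Forms.}
The function $\sqrt\mu$ is a finitely supported unit vector in $\ell_2(\mathbb Z^{\pairs})$. The squared modulus of its Fourier transform is therefore a probability density on forms. Draw $\theta$ from this density. By Parseval's identity,
\[
\sum_z\Big(\sqrt{\mu(z+w)}-\sqrt{\mu(z)}\Big)^2=\Ex\big[4\sin^2(\pi\,\theta\cdot w)\big].
\]
The left side lies between $\tv(w)^2$ and $2\tv(w)$. Using $2\|a\|\le|\sin\pi a|\le\pi\|a\|$, we obtain
\begin{equation}\label{eq:fourier}
8\,\Ex\|\theta\cdot w\|^2\ \le\ \tv(w)\ \le\ 2\pi\sqrt{\Ex\|\theta\cdot w\|^2}.
\end{equation}
The first inequality, Step 3 and Jensen's inequality give $\Ex|\theta|_F\le J^{1/4}+n^2/\sqrt P$. By the choice of $P$, this is at most $10^{-4}/\Lambda$.

Now average over the ordering. Lemma~\ref{lem:chain} gives $\Ex\|\theta_e\|^2\le\Ex\|\theta_e\|\le2\cdot10^{-4}$, and then the second inequality of~\eqref{eq:fourier} gives $\Ex\tv(\one_e)<0.09$. Any guess of $\beta$ is correct with probability at most $(1+\tv(\one_e))/2$. Overall, the probability of a correct guess is at most $0.02+0.545<2/3$, a contradiction.
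\end{proofof}

\subsection{Bounding the Rank}\label{sec:rank}

\begin{proofof}{Lemma~\ref{lem:rank}}
Let $f_1,\dots,f_r$ be independent over $\emptyset$. In particular, these pairs are distinct. Fix $j$, and let $T=\{f_1,\dots,f_{j-1}\}$. There is a form $\theta$ with $a:=\|\theta_{f_j}\|>L|\theta|_T$. After multiplying it by the integer $\lfloor1/(2a)\rfloor$, we have $\|\theta_{f_j}\|>1/4$ and $|\theta|_T\le1/L$.

By fixing a suitable value of $X'$, we find a constant $y$ with $\Ex\|\theta\cdot X-y\|\le1/L$. Dropping the coordinates in $T$ changes $\theta\cdot X$ by at most $|T|/L$. Hence
\[
\Ex\Big\|\sum_{f\notin T}\theta_fX_f-y\Big\|\le\frac{n^2}{L}=\frac1{80},
\]
and with probability at least $0.9$ this distance is less than $1/8$. Given the other coordinates outside $T$, at most one value of $X_{f_j}$ makes it less than $1/8$, because $\|\theta_{f_j}\|>1/4$.

So $X_{f_j}$ can be predicted from the coordinates outside $\{f_1,\dots,f_j\}$ with error at most $0.1$. By Fano's inequality, its entropy given these coordinates is less than $1/2$. Apply the chain rule, revealing first the coordinates outside the sequence and then $f_r,\dots,f_1$. This gives $\Ent(X)\le|\pairs|-r/2$.
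\end{proofof}

\subsection{Propagating Along the Chain}\label{sec:chain}

The purpose of the reservoir is to make the rank of a random clique proportional to its number of nodes. For a prefix of the ordering that lies in the reservoir, we write $B\subseteq F$ for the pairs inside the prefix, and $V'$ for the nodes outside it. Given the prefix, the order of $V'$ is uniform.

\begin{claim}\label{claim:reservoir}
For every integer $1\le a\le n/2$ there is a prefix length, less than $\lfloor n/2\rfloor$, such that a uniform $a$-subset $O$ of $V'$ satisfies $\Ex\rank\big(\binom O2\mid B\big)\le6ar/n$. The expectation is over both the prefix and $O$.
\end{claim}
\begin{proof}
The reservoir contains at least $n/(6a)$ consecutive groups of $a$ nodes. In each group, take a longest sequence of pairs that is independent over all pairs of earlier nodes. The concatenation of these sequences is independent over $\emptyset$, so their lengths sum to at most $r$. Choose the group with the smallest expected length, and take the prefix before it.
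\end{proof}

For part (a), we find a large set of pairs that control one another, and then double the distance in each step.

\begin{proofof}{Lemma~\ref{lem:chain}(a)}
Let $q=\lfloor b/\lambda\rfloor$. For small $c'$ we have $q\ge1$ and $q=\Omega(n/(t\log n))$. Apply Claim~\ref{claim:reservoir} with $a=q+2$, and fix the prefix.

\subparagraph*{Removing unsupported pairs.}
Start with $A=\binom{V'}2$. A set $W\subseteq V'\setminus f$ \emph{supports} a pair $f\in A$ if $f$ is controlled by
\[
B\cup\Big(\Big(A\cap\tbinom{W\cup f}{2}\Big)\setminus\{f\}\Big).
\]
As long as some $f\in A$ is supported by fewer than half of the $q$-subsets of $V'\setminus f$, remove one such $f$ from $A$. Let $\varepsilon$ be the fraction of $\binom{V'}2$ that is eventually removed.

Let $O$ be a uniform $a$-subset of $V'$. Consider the removed pairs $f\subseteq O$ that were not supported by $O\setminus f$ at the time of their removal. Their expected number is at least $\frac\varepsilon2\binom a2$. Listed in reverse order of removal, they are independent over $B$, since the predecessors of $f$ in this list were still in $A$ when $f$ was removed. Averaging over the prefix, Claim~\ref{claim:reservoir} gives
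\[
\Ex\varepsilon\le\frac{24r}{n(q+1)}=O(c').
\]
From now on $A$ is the final set, which depends only on the prefix. Since $e$ is a uniform pair in $V'$, we have $\Pr[e\notin A]=O(c')$.

\subparagraph*{Doubling the distance.}
Let $f\in A$. A uniform $b$-subset of $V'\setminus f$ can be generated by taking the union of $\lambda$ independent uniform $q$-subsets and padding it at random. It therefore supports $f$ with probability at least $1-2^{-\lambda}$. By a union bound over pairs of positions, the following holds with probability at least $1-1/n$: every $f\in A$ with endpoints in $U_i$ and $U_j$, where $j-i\ge2$, is supported by the middle block $U_{\lfloor(i+j)/2\rfloor}$.

Assume this event. We show by induction on $z$ that every $f\in A$ whose endpoints lie in blocks at most $2^z$ apart satisfies $\|\theta_f\|\le L^z|\theta|_F$ for all $\theta$. If the blocks are equal or adjacent, then $f\in F$ and there is nothing to prove. Otherwise, $f$ is controlled by $B\subseteq F$ together with pairs of $A$ that lie inside the middle block or join it to an endpoint of $f$. The endpoints of these pairs are at most $2^{z-1}$ blocks apart, so $\|\theta_f\|\le L\cdot L^{z-1}|\theta|_F$.

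Thus, except with probability $O(c')+1/n\le10^{-4}$, every form satisfies $\|\theta_e\|\le\Lambda|\theta|_F$.
\end{proofof}

Each doubling costs a factor of $L$. For part (b) we move one block at a time, and make the errors add up instead.

\begin{proofof}{Lemma~\ref{lem:chain}(b)}
Apply Claim~\ref{claim:reservoir} with $a=2b+1$. For a node $u$ and a set $W$, let $uW$ be the set of pairs joining $u$ to $W$. Reveal the nodes of $O$ in random order. For each node $u$, with $W$ the set of its predecessors, consider $\rank(uW\mid B\cup\binom W2)$. By concatenation, these ranks sum to at most $\rank(\binom O2\mid B)$. Hence there is an integer $j\in(b/2,b]$ such that, for a uniform $u\in V'$ and a uniform $2j$-subset $W$ of $V'\setminus\{u\}$,
\begin{equation}\label{eq:star}
\Ex\rank\Big(uW\ \Big|\ B\cup\tbinom W2\Big)\le\frac{36r}{n}.
\end{equation}

Now let $u$ be the first node of $U_0$, and let $U_i'$ be the first $j$ nodes of $U_i$. Let $\alpha_i(\theta)$ be the average of $\|\theta_{\{u,y\}}\|$ over $y\in U_i'$, and let $\delta=1/(Ln)$.

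\subparagraph*{One step.}
Fix $1\le i\le t$, and condition on the prefix, on $u$, and on $W=U_i'\cup U_{i+1}'$. The split of $W$ into its two halves is still uniform. Let $B'=B\cup\binom W2\subseteq F$, and let $T$ be a longest sequence in $uW$ that is independent over $B'$. Then $B'\cup T$ controls every pair in $uW$.

Cut $\mathbb R/\mathbb Z$ into arcs of length $\delta$. Classify the forms with $|\theta|_{B'}\le\delta$ by the arcs that contain their coordinates in $T$. This gives at most $\delta^{-|T|}$ classes. Two forms in one class satisfy $|\theta-\theta'|_{B'\cup T}\le2\delta$, so they differ by at most $2L\delta=2/n$ on every pair in $uW$.

Fix a representative of each class. For each representative, Hoeffding's inequality for sampling without replacement~\cite{Hoe63} gives $\Pr[\alpha_{i+1}-\alpha_i>y]\le e^{-2jy^2}$ for all $y>0$. A union bound over the classes shows that
\[
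\Ex\sup_{|\theta|_{B'}\le\delta}\big(\alpha_{i+1}(\theta)-\alpha_i(\theta)\big)\le\frac4n+O\left(\sqrt{\frac{(|T|+1)\log n}{j}}\right).
\]

\subparagraph*{Summing the steps.}
Let $\xi$ be the supremum of $\alpha_{t+1}(\theta)$ over the forms with $|\theta|_F\le\delta$. These forms have $\alpha_1(\theta)\le\delta$, since $uU_1\subseteq F$. Summing over $i$, and using~\eqref{eq:star}, Jensen's inequality and $j=\Omega(n/t)$, we get
\[
\Ex\xi\le\delta+\frac{4t}{n}+O\left(\frac{\sqrt{(r+n)\,t^3\log n}}{n}\right)=O(\sqrt{c'})\le10^{-4}.
\]
Every form satisfies $\alpha_{t+1}(\theta)\le\xi+|\theta|_F/\delta$, because the right side exceeds $1$ when $|\theta|_F>\delta$. Finally, permuting the nodes of $U_{t+1}'$ does not change $F$, and so does not change the distribution of the random form $\theta$. Therefore $\Ex\|\theta_e\|=\Ex\alpha_{t+1}(\theta)\le10^{-4}+Ln\cdot\Ex|\theta|_F$.
\end{proofof}

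\section{Discussion: Intuition Regarding the Remaining Gaps}

\subparagraph*{The constant in the stretch.}
With $\tO(n^{1+1/k})$ space, one level of our clustering reduces the number of clusters by a factor of $n^{2/k}$ and adds three edges to the radius. Stretch $2k-1$ would require the same reduction with two edges. The extra edge is spent on passing through the center of a star, which is what lets the members share their samples. We do not know whether stretch exactly $2k-1$ is possible with a number of passes that does not depend on $k$.

\subparagraph*{One pass on simple graphs.}
Our lower bound uses large multiplicities both in the random phases and in the final graph, where they make the algorithm insensitive to each individual pair of $F$. Some such assumption is needed for Theorem~\ref{thm:lower}(a), since~\cite{FKN21} beat that bound on simple graphs. Proving a polynomial lower bound on the stretch of arbitrary one-pass algorithms for simple graphs remains open.

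\end{document}
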